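\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}{Claim}[theorem]
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}{Question}
\newtheorem*{problem}{Problem}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\cc}{\mathfrak{c}}
\newcommand{\nc}{\mathfrak{nc}}
\newcommand{\cat}{{}^\smallfrown}

\begin{document}

\title{Semiladders and unconditional sequences}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 46B26, Secondary 03E35, 03E55, 06A12, 46B15}
\keywords{unconditional basic sequence, semiladder, quasi-product, real-valued measurable cardinal}

\begin{abstract}
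In 2008, Dodos, Lopez-Abad and Todorcevic asked whether some $\beth_n$ can bound the density of the Banach spaces that have no unconditional basic sequence. Such a space of density $\cc$ exists in $\mathsf{ZFC}$. We show that, consistently relative to one strongly compact cardinal, there is no larger one: every Banach space of density greater than $\cc$ contains an unconditional basic sequence, and even one of length $\cc$. The proof indexes the dual space by a join-semilattice that has small principal ideals and carries a fine measure.
\end{abstract}
\maketitle

\section{Introduction}

A sequence $\langle y_\xi \mid \xi<\kappa\rangle$ of nonzero vectors of a Banach space is an \emph{unconditional basic sequence} if there is a constant $C$ such that
\begin{equation}\label{eq:unc}
\Big\|\sum_{\xi\in F}c_\xi y_\xi\Big\|\le C\,\Big\|\sum_{\xi\in G}c_\xi y_\xi\Big\|
\end{equation}
for all finite $F\subseteq G\subseteq\kappa$ and all scalars $c_\xi$. If $C=1$ works, the sequence is \emph{$1$-suppression unconditional}. The length $\kappa$ is always infinite, and it is $\omega$ when not specified.

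Gowers and Maurey \cite{GM93} constructed an infinite-dimensional Banach space with no unconditional basic sequence. By an earlier theorem of Ketonen \cite{Ket74}, the density of such a space is below the first $\omega$-Erd\H{o}s cardinal, if there is one. Dodos, Lopez-Abad and Todorcevic \cite{DLT11} write $\nc$ for the least cardinal $\lambda$ such that every Banach space of density at least $\lambda$ contains an unconditional basic sequence. There is a reflexive space of density $\aleph_1$ without such sequences \cite{ALT05}, and Argyros and Tolias \cite{AT04} found a space of density $\cc=2^{\aleph_0}$ without them. Thus $\nc\ge\cc^+$ in $\mathsf{ZFC}$. The following is Question~1 of \cite{DLT11}.

\begin{problem}
Is $\nc$ bounded above by $\beth_\omega$, by one of the cardinals $\beth_n$ with $n\in\omega$, or by one of the cardinals $\beth_n^{+\omega}$?
\end{problem}

In the same paper, $\nc\le\beth_\omega$ is shown to be consistent with $\mathsf{GCH}$, relative to infinitely many strongly compact cardinals. This gives consistent positive answers for $\beth_\omega$ and for the $\beth_n^{+\omega}$, and leaves the $\beth_n$ open. The partition principle used there is false at every $\cc^{+n}$, so it cannot give a bound below $\cc^{+\omega}$.

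Smaller bounds are known under additional structure. Lopez-Abad and Todorcevic \cite{LT13} proved that, if Lebesgue measure extends to all sets of reals, then every normalized weakly null sequence of length $\cc$ has an unconditional subsequence. Recently, OpenAI \cite{Ope26} proved that every infinite-dimensional Banach space has an infinite-dimensional separable quotient when $\cc$ is real-valued measurable, by finding unconditional basic sequences in certain dual spaces. The example of Argyros and Tolias shows that neither argument can apply to all spaces of density $\cc$.

For Theorem~\ref{thm:main2} below, we use Notaro's construction of \emph{semiladders} \cite{Not25}. To attain Ditor's bound \cite{Dit84} on the size of a join-semilattice of finite breadth, he forms repeated quasi-products with chains. Each step lowers the size of the principal ideals by one cardinal and keeps the size of the semilattice. We observe that each step also absorbs a uniform measure on the chain, so that the final semiladder carries a measure concentrating on every upper cone. We then use the semiladder to index the dual of a Banach space $X$. A principal ideal is too small to separate the points of $X$, so it determines a unit vector on which its functionals vanish. This transfers the measure to the unit sphere of $X$, where it becomes \emph{annihilating}: every functional vanishes almost everywhere.

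We prove three theorems.

\begin{theorem}\label{thm:main1}
Let $\kappa$ be a real-valued measurable cardinal, and let $X$ be a Banach space that has a $\kappa$-additive annihilating measure. Then $X$ contains an isomorphic copy of $\ell_1(\kappa)$ or a $1$-suppression unconditional basic sequence of length $\kappa$.
\end{theorem}

\begin{theorem}\label{thm:main2}
Let $n\in\omega$, and suppose that $\cc^{+m}$ carries a uniform $\cc$-additive measure for every $m\le n$. Then every Banach space $X$ of density greater than $\cc$ with $|X^*|\le\cc^{+n}$ contains an unconditional basic sequence of length $\cc$. If $2^{\cc^+}\le\cc^{+n}$, then the restriction on $|X^*|$ can be dropped.
\end{theorem}

\begin{theorem}\label{thm:main3}
Let $\kappa$ be strongly compact. After adding $\kappa$ random reals, every Banach space of density greater than $\cc$ contains an unconditional basic sequence of length $\cc$.
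\end{theorem}

The closest antecedent of Theorem~\ref{thm:main1} is the sampling lemma of \cite{Ope26}, and we follow its scheme of selecting vectors by iterated integrals. The difficulty in such a scheme is that a functional chosen from later vectors must vanish on earlier ones. In \cite{Ope26}, the vectors lie in a dual space and are coded in the bidual of a separable space without $\ell_1$. The relevant evaluations are then Borel, and Fubini's theorem applies. An arbitrary Banach space offers no such coding. We show instead that, if $X$ does not contain $\ell_1(\kappa)$, then a random functional is controlled by fewer than $\kappa$ fixed ones (Proposition~\ref{prop:control}).

Theorem~\ref{thm:main2} involves measures on finitely many cardinals only. For $n=2$, all of its hypotheses hold after adding $\kappa$ random reals to a model of $\mathsf{GCH}$ in which $\kappa$ is $\kappa^{++}$-strongly compact (Remark~\ref{rmk:local}). For Asplund spaces, two measures suffice and cardinal arithmetic plays no role.

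\begin{corollary}\label{cor:asplund}
If $\cc$ and $\cc^+$ carry uniform $\cc$-additive measures, then every Asplund space of density greater than $\cc$ contains an unconditional basic sequence of length $\cc$.
\end{corollary}

Theorem~\ref{thm:main3} uses a different semilattice with small principal ideals, and needs no assumption on the continuum function. Combined with the example of Argyros and Tolias, it gives the least value that $\nc$ can take.

\begin{corollary}\label{cor:nc}
If the existence of a strongly compact cardinal is consistent, then so is $\nc=\cc^+$.
\end{corollary}

In this model $\nc\le\beth_n$ for every $n\ge2$, whereas $\nc>\beth_1$ in $\mathsf{ZFC}$. Hence the remaining cases of the Problem have positive answers too. As in \cite{DLT11}, these answers are consistency results. Compared with the theorem proved there, the bound drops from $\beth_\omega$ to $\cc^+$, one strongly compact cardinal replaces infinitely many, and the sequences have length $\cc$ rather than $\omega$. On the other hand, $\cc$ is weakly inaccessible in our model.

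By a result of Hagler and Johnson (see \cite[Proposition 16]{ADK08}), if $X^*$ contains an unconditional basic sequence, then $X$ has an infinite-dimensional separable quotient with an unconditional basis. Since the density of $X^*$ is at least that of $X$, we also obtain the following.

\begin{corollary}
In the model of Theorem~\ref{thm:main3}, every Banach space of density greater than $\cc$ has an infinite-dimensional separable quotient with an unconditional basis.
\end{corollary}

Section~\ref{sec:prelim} fixes notation and records the results that we quote. Section~\ref{sec:measures} constructs fine measures on semiladders and turns them into annihilating measures. The three theorems are proved in Sections~\ref{sec:thm1}, \ref{sec:thm2} and \ref{sec:thm3}, and Section~\ref{sec:questions} lists some questions.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notation and basic concepts}
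We follow \cite{Jec03} for set theory. All Banach spaces are real. The unit sphere and the closed unit ball of $X$ are $S_X$ and $B_X$. For $D\subseteq X^*$ we let
\[
D_\perp=\{x\in X\mid f(x)=0\text{ for all }f\in D\}.
\]

By a \emph{measure on a set $I$} we mean a countably additive probability defined on \emph{all} subsets of $I$. When the $\sigma$-algebra may be smaller, we speak of a probability space. A measure is \emph{$\kappa$-additive} if every union of fewer than $\kappa$ null sets is null. The image of a $\kappa$-additive measure under any map is $\kappa$-additive. A measure on a cardinal $\lambda$ is \emph{uniform} if all sets of cardinality less than $\lambda$ are null.

An uncountable cardinal $\kappa$ is \emph{real-valued measurable} if it carries a uniform $\kappa$-additive measure. We use two classical facts (see \cite[Chapters 10 and 22]{Jec03}).

\begin{theorem}[Ulam; Prikry \cite{Pri75}]\label{thm:prikry}
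Every real-valued measurable cardinal is weakly inaccessible. If $\cc$ is real-valued measurable, then $2^\lambda=\cc$ for every infinite $\lambda<\cc$.
\end{theorem}

Given measures $\mu$ on $I$ and $\nu$ on $J$, define a measure on $I\times J$ by
\[
(\mu\ltimes\nu)(A)=\int_I\nu(A_i)\,d\mu(i),\qquad\text{where } A_i=\{j\in J\mid (i,j)\in A\}.
\]
A set $A$ is null if and only if $A_i$ is $\nu$-null for $\mu$-almost every $i$. Hence $\mu\ltimes\nu$ is $\kappa$-additive when both factors are. The operation $\ltimes$ is associative, but the order of the factors matters. We let $\mu^0$ be the point mass at the empty tuple and $\mu^{r+1}=\mu\ltimes\mu^r$, so that $\mu^{j+r}=\mu^j\ltimes\mu^r$.

\subsection{Notaro's theorem}
For an element $s$ of a join-semilattice $S$, the \emph{principal ideal} ${\downarrow}s$ is $\{t\in S\mid t\le s\}$, and the \emph{upper cone} ${\uparrow}s$ is $\{t\in S\mid t\ge s\}$. Ordinals are regarded as join-semilattices under their usual order. The next definition is from \cite{Not25}.

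\begin{definition}\label{def:qp}
A \emph{quasi-product} of join-semilattices $P$ and $Q$ is a join-semilattice on the set $P\times Q$ such that:
\begin{enumerate}[label={\upshape(q\arabic*)}]
\item\label{q1} for each $p\in P$, the map $q\mapsto(p,q)$ is an order-embedding;
\item\label{q2} the projection onto $P$ preserves joins.
\end{enumerate}
An \emph{$(n,\kappa)$-semiladder} is a join-semilattice whose principal ideals have cardinality less than $\kappa$, and in which there are no $n+1$ elements whose pairwise joins all equal one element strictly above each of them.
\end{definition}

We need Theorem~1 of \cite{Not25} in the following form, which is what its proof establishes.

\begin{theorem}[Notaro]\label{thm:notaro}
Let $\kappa$ be an uncountable regular cardinal and $n\in\omega$. There are join-semilattices $P_0,\dots,P_n$ such that $P_0=\kappa^{+n}$, each $P_{i+1}$ is a quasi-product of $P_i$ and $\kappa^{+(n-i-1)}$, and $P_n$ is an $(n+1,\kappa)$-semiladder of cardinality $\kappa^{+n}$.
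\end{theorem}

Of the properties of $P_n$, we use the size of its principal ideals and its decomposition into quasi-products.

\subsection{Solovay's theorem}
The next result of \cite{Sol71} is usually stated for $I=\kappa$. The proof is the same for any set $I$, and we recall it.

\begin{theorem}[Solovay]\label{thm:solovay}
Let $\kappa$ be strongly inaccessible, let $\mathcal U$ be a $\kappa$-complete ultrafilter on a set $I$, and let $(\mathbb B,m)$ be a probability measure algebra. Then $\mathbb B$ forces that there is a $\kappa$-additive measure on $I$ giving measure one to every member of $\mathcal U$.
\end{theorem}

\begin{proof}
Every function from $I$ to a set of cardinality less than $\kappa$ is constant on a member of $\mathcal U$. Given a name $\dot A$ for a subset of $I$ and $b\in\mathbb B$, let $m_{\dot A}(b)$ be the value that $i\mapsto m(b\wedge[\![i\in\dot A]\!])$ takes on a member of $\mathcal U$. Then $m_{\dot A}$ is countably additive and $m_{\dot A}\le m$. Its Radon--Nikodym derivative $f_{\dot A}$ names a real in $[0,1]$. If $b\Vdash\dot A=\dot B$, then $f_{\dot A}$ and $f_{\dot B}$ agree on $b$. So, for a generic filter $G$, we may define $\mu(\dot A^G)=f_{\dot A}^G$. Clearly $\mu(A)=1$ for $A\in\mathcal U$.

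Suppose that $\theta<\kappa$ and that $\dot A$ is forced to be the disjoint union of sets $\dot A_\xi$, for $\xi<\theta$. For each $b$, the sequence $\langle m(b\wedge[\![i\in\dot A_\xi]\!])\mid\xi<\theta\rangle$ is the same for all $i$ in some member of $\mathcal U$. Hence $m_{\dot A}=\sum_\xi m_{\dot A_\xi}$. It follows that all but countably many $f_{\dot A_\xi}$ vanish and that $f_{\dot A}=\sum_\xi f_{\dot A_\xi}$. Thus $\mu$ is a $\kappa$-additive measure.
\end{proof}

\section{Measuring semiladders}\label{sec:measures}

\begin{definition}
A measure on a join-semilattice is \emph{fine} if every upper cone has measure one.
\end{definition}

On a regular cardinal, the fine measures are exactly the uniform ones. In a quasi-product, upper cones need not be rectangles, but they are still large for the iterated measure.

\begin{lemma}\label{lemma:qp}
Let $\mu$ and $\nu$ be fine measures on join-semilattices $P$ and $Q$. Then $\mu\ltimes\nu$ is fine on every quasi-product of $P$ and $Q$.
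\end{lemma}

\begin{proof}
Fix $(p,q)\in P\times Q$ and $p'\ge p$. By \ref{q2}, there is $q'\in Q$ with
\[
(p,q)\vee(p',q)=(p',q').
\]
By \ref{q1}, every $q''\ge q'$ satisfies $(p',q'')\ge(p',q')\ge(p,q)$. So the section of ${\uparrow}(p,q)$ at $p'$ contains ${\uparrow}q'$, and has $\nu$-measure one. This holds for all $p'\in{\uparrow}p$, and $\mu({\uparrow}p)=1$.
\end{proof}

The next proposition is a local form, for measures, of Ketonen's theorem that uniform ultrafilters on regular cardinals yield fine ultrafilters \cite{Ket72}.

\begin{proposition}\label{prop:fine}
For an uncountable regular cardinal $\kappa$ and $n\in\omega$, the following are equivalent:
\begin{enumerate}[label={\upshape(\arabic*)}]
\item\label{fine1} $\kappa^{+m}$ carries a uniform $\kappa$-additive measure for every $m\le n$.
\item\label{fine2} Some $(n+1,\kappa)$-semiladder of cardinality $\kappa^{+n}$ carries a fine $\kappa$-additive measure.
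\item\label{fine3} Some join-semilattice of cardinality $\kappa^{+n}$, whose principal ideals have cardinality less than $\kappa$, carries a fine $\kappa$-additive measure.
\end{enumerate}
\end{proposition}

\begin{proof}
\ref{fine1}$\Rightarrow$\ref{fine2}: Let $\nu_m$ be a uniform $\kappa$-additive measure on $\kappa^{+m}$, and let $P_0,\dots,P_n$ be as in Theorem~\ref{thm:notaro}. By Lemma~\ref{lemma:qp} and induction on $i\le n$, the $\kappa$-additive measure $\nu_n\ltimes\dots\ltimes\nu_{n-i}$ is fine on $P_i$.

\ref{fine2}$\Rightarrow$\ref{fine3} is trivial.

\ref{fine3}$\Rightarrow$\ref{fine1}: Let $S$ and $\mu$ be as in \ref{fine3}, and let $m\le n$. Choose distinct $t_\xi\in S$, for $\xi<\kappa^{+m}$, and put $g(s)=\sup\{\xi\mid t_\xi\le s\}$. Since $|{\downarrow}s|<\kappa$, the map $g$ takes values in $\kappa^{+m}$. Moreover $g\ge\xi$ on ${\uparrow}t_\xi$. Hence the image of $\mu$ under $g$ is uniform.
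\end{proof}

We now pass to Banach spaces.

\begin{definition}
An \emph{annihilating measure} for a Banach space $X$ is a measure $\mu$ on $S_X$ such that $\mu(\{y\in S_X\mid f(y)=0\})=1$ for every $f\in X^*$.
\end{definition}

\begin{proposition}\label{prop:annihilating}
Let $\kappa$ be uncountable, and let $S$ be a join-semilattice whose principal ideals have cardinality less than $\kappa$ and which carries a fine $\kappa$-additive measure. Let $X$ be a Banach space such that $|X^*|\le|S|$ and $|X|>2^\lambda$ for every infinite $\lambda<\kappa$. Then $X$ has a $\kappa$-additive annihilating measure.
\end{proposition}

\begin{proof}
Fix a surjection $s\mapsto f_s$ from $S$ onto $X^*$. For $s\in S$, consider the linear map
\[
X\to\mathbb R^{{\downarrow}s},\qquad x\mapsto\langle f_t(x)\mid t\le s\rangle.
\]
Its codomain has cardinality $2^\lambda$, where $\lambda=|{\downarrow}s|+\aleph_0<\kappa$. So the map is not injective, and we can choose $y_s\in S_X$ in its kernel. Let $\mu$ be the image of the fine measure under $s\mapsto y_s$. For each $t\in S$ we have $f_t(y_s)=0$ for all $s\in{\uparrow}t$. Thus $f_t$ vanishes $\mu$-almost everywhere.
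\end{proof}

\section{Proof of Theorem~\ref{thm:main1}}\label{sec:thm1}

Throughout this section, $\kappa$ is real-valued measurable. In particular, it is regular and greater than $\omega_1$. We begin with a precaliber property.

\begin{lemma}\label{lemma:precaliber}
Let $(\Omega,\Sigma,\nu)$ be a probability space in which $\Sigma$ is generated by fewer than $\kappa$ sets. Let $A_\alpha\in\Sigma$, for $\alpha<\kappa$, have positive measure. Then there is $H\subseteq\kappa$ of cardinality $\kappa$ such that $\nu(\bigcap_{\alpha\in F}A_\alpha)>0$ for every nonempty finite $F\subseteq H$.
\end{lemma}

\begin{proof}
Fix a uniform $\kappa$-additive measure $\eta$ on $\kappa$, and an algebra $\mathcal A$ of cardinality less than $\kappa$ that generates $\Sigma$. For $\alpha<\kappa$ and $k\in\omega$, choose $B_{\alpha,k}\in\mathcal A$ with $\nu(A_\alpha\mathbin{\triangle}B_{\alpha,k})<2^{-k}$.

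For each $k$, the map $\alpha\mapsto B_{\alpha,k}$ has fewer than $\kappa$ fibers. Only countably many of them have positive $\eta$-measure, and the union of the others is null. Hence there are a countable $\mathcal A_0\subseteq\mathcal A$ and a set $K\subseteq\kappa$ with $\eta(K)=1$ such that $B_{\alpha,k}\in\mathcal A_0$ for all $\alpha\in K$ and $k\in\omega$. For $\alpha\in K$, the set $A_\alpha$ agrees almost everywhere with $\liminf_kB_{\alpha,k}$, which belongs to $\sigma(\mathcal A_0)$.

Let $\langle\mathcal Q_j\mid j\in\omega\rangle$ be a refining sequence of finite partitions of $\Omega$ that generates $\sigma(\mathcal A_0)$. For $z\in\Omega$, let $Q_j(z)$ be the cell of $\mathcal Q_j$ containing $z$, and put
\[
d_j(\alpha,z)=\frac{\nu(A_\alpha\cap Q_j(z))}{\nu(Q_j(z))},
\]
with value $0$ if the denominator vanishes. Each $d_j$ is measurable for the product $\sigma$-algebra $\mathcal P(\kappa)\otimes\Sigma$, and so is the set
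\[
E=\{(\alpha,z)\mid d_j(\alpha,z)\to1\}.
\]
By the martingale convergence theorem, for $\alpha\in K$ the section $E_\alpha$ contains almost all of $A_\alpha$. So $E$ has positive product measure. By Fubini's theorem, there is $z\in\Omega$ such that $H=\{\alpha\mid(\alpha,z)\in E\}$ has positive $\eta$-measure. In particular, $|H|=\kappa$.

If $F\subseteq H$ is finite and nonempty, choose $j$ such that $d_j(\alpha,z)>1-1/|F|$ for all $\alpha\in F$. Then $Q_j(z)$ has positive measure, and so does its intersection with $\bigcap_{\alpha\in F}A_\alpha$.
\end{proof}

The following proposition takes the place of an interchange of integrals. The way $\ell_1(\kappa)$ is extracted in its proof goes back to Rosenthal's independence criterion \cite{Ros74} and to the work of Haydon, Argyros and Plebanek on nonseparable measures \cite{Hay77,Arg82,Ple97}.

\begin{proposition}\label{prop:control}
Let $X$ be a Banach space containing no isomorphic copy of $\ell_1(\kappa)$, let $\nu$ be a measure on a set $\Omega$, and let $\varphi:\Omega\to B_{X^*}$ be any map. Then there is $D\subseteq X^*$ with $|D|<\kappa$ such that, for every $x\in D_\perp$,
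\[
\varphi(z)(x)=0\quad\text{for $\nu$-almost every }z\in\Omega.
\]
\end{proposition}

\begin{proof}
For $x\in X$, let $Tx$ be the bounded function $z\mapsto\varphi(z)(x)$ on $\Omega$. Call a function \emph{almost $\Sigma$-measurable} if it agrees $\nu$-almost everywhere with a $\Sigma$-measurable one.

Suppose first that there is an algebra $\mathcal A$ of subsets of $\Omega$, with $|\mathcal A|<\kappa$, such that every $Tx$ is almost $\sigma(\mathcal A)$-measurable. For $A\in\mathcal A$, define $g_A\in X^*$ by $g_A(x)=\int_ATx\,d\nu$, and let $D=\{g_A\mid A\in\mathcal A\}$. If $x\in D_\perp$, then $Tx$ has integral zero on every member of $\mathcal A$, and hence on every member of $\sigma(\mathcal A)$. So $Tx=0$ almost everywhere, as required.

Now suppose that there is no such algebra. We will embed $\ell_1(\kappa)$ into $X$, which is a contradiction. Recursively choose $u_\alpha\in B_X$, for $\alpha<\kappa$, so that $h_\alpha=Tu_\alpha$ is not almost $\Sigma_\alpha$-measurable, where $\Sigma_\alpha$ is the $\sigma$-algebra generated by $\{h_\beta\mid\beta<\alpha\}$. This is possible because $\Sigma_\alpha$ is generated by at most $|\alpha|+\aleph_0$ sets.

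For $\alpha<\kappa$ and a rational $a$, fix $\Sigma_\alpha$-measurable versions of the conditional probabilities below, and let
\[
L_\alpha(a)=\{\nu(h_\alpha<a\mid\Sigma_\alpha)>0\},\qquad
U_\alpha(a)=\{\nu(h_\alpha>a\mid\Sigma_\alpha)>0\}.
\]
Up to null sets, $\{h_\alpha<a\}\subseteq L_\alpha(a)$ and $\{h_\alpha>a\}\subseteq U_\alpha(a)$.

\begin{claim}\label{claim:split}
For each $\alpha<\kappa$, there are rationals $a<b$ such that $L_\alpha(a)\cap U_\alpha(b)$ has positive measure.
\end{claim}

\begin{proof}
Otherwise, $L_\alpha(a)\cap\{h_\alpha>b\}$ is null for all rationals $a<b$. Then, up to null sets,
\[
\{h_\alpha<a\}\subseteq L_\alpha(a)\subseteq\{h_\alpha\le a\}
\]
for every rational $a$. So $h_\alpha(z)=\inf\{a\in\mathbb Q\mid z\in L_\alpha(a)\}$ for almost every $z$. This makes $h_\alpha$ almost $\Sigma_\alpha$-measurable, contrary to its choice.
\end{proof}

For each $\alpha$, fix $a_\alpha<b_\alpha$ as in Claim~\ref{claim:split}, and let $A_\alpha=L_\alpha(a_\alpha)\cap U_\alpha(b_\alpha)\in\Sigma_\alpha$. If $\mathrm{cf}(\alpha)=\omega_1$, then $\Sigma_\alpha=\bigcup_{\beta<\alpha}\Sigma_\beta$. By Fodor's lemma, there are $\beta<\kappa$, rationals $a<b$, and a stationary set $W\subseteq\kappa\setminus(\beta+1)$ such that
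\[
A_\alpha\in\Sigma_\beta\quad\text{and}\quad(a_\alpha,b_\alpha)=(a,b)\qquad\text{for all }\alpha\in W.
\]
Apply Lemma~\ref{lemma:precaliber} to $(\Omega,\Sigma_\beta,\nu)$. We obtain $H\subseteq W$ of cardinality $\kappa$ such that all finite intersections of the sets $A_\alpha$, for $\alpha\in H$, have positive measure.

\begin{claim}\label{claim:independent}
Let $\alpha_1<\dots<\alpha_k$ belong to $H$, and let each $R_i$ be either $\{h_{\alpha_i}<a\}$ or $\{h_{\alpha_i}>b\}$. Then $R_1\cap\dots\cap R_k\ne\emptyset$.
\end{claim}

\begin{proof}
Put $B_0=A_{\alpha_1}\cap\dots\cap A_{\alpha_k}$ and $B_i=B_{i-1}\cap R_i$. We show by induction that $\nu(B_i)>0$. This holds for $i=0$ by the choice of $H$. For $i\ge1$, the set $B_{i-1}$ belongs to $\Sigma_{\alpha_i}$, since $B_0\in\Sigma_\beta$ and $\alpha_l<\alpha_i$ for $l<i$. Therefore
\[
\nu(B_i)=\int_{B_{i-1}}\nu(R_i\mid\Sigma_{\alpha_i})\,d\nu.
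\]
The integrand is strictly positive on $A_{\alpha_i}\supseteq B_{i-1}$, and $\nu(B_{i-1})>0$. So $\nu(B_i)>0$.
\end{proof}

Let $\alpha_1<\dots<\alpha_k$ belong to $H$, and let $c_1,\dots,c_k$ be scalars. By Claim~\ref{claim:independent}, there are $z,z'\in\Omega$ such that, for each $i$:
\begin{itemize}
\item $h_{\alpha_i}(z)>b$ and $h_{\alpha_i}(z')<a$ if $c_i\ge0$;
\item $h_{\alpha_i}(z)<a$ and $h_{\alpha_i}(z')>b$ if $c_i<0$.
\end{itemize}
Applying the functional $\frac12(\varphi(z)-\varphi(z'))\in B_{X^*}$, we get
\[
\frac{b-a}{2}\sum_i|c_i|\le\Big\|\sum_ic_iu_{\alpha_i}\Big\|\le\sum_i|c_i|.
\]
Thus $\langle u_\alpha\mid\alpha\in H\rangle$ is equivalent to the unit vector basis of $\ell_1(\kappa)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main1}]
Let $\mu$ be a $\kappa$-additive annihilating measure for $X$, and assume that $X$ contains no copy of $\ell_1(\kappa)$. For each finite tuple $t$ of unit vectors, choose functionals $\varphi_k(t)\in B_{X^*}$, for $k\in\omega$, such that
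\begin{equation}\label{eq:norming}
\|x\|=\sup_k|\varphi_k(t)(x)|\qquad\text{for all $x$ in the linear span of }t.
\end{equation}
For $w=\langle w_j\mid j<N\rangle\in S_X^N$ and $F\subseteq N$, let $w_F$ be the subtuple of $w$ determined by $F$. Say that $w$ is \emph{free} if
\[
\varphi_k(w_F)(w_j)=0\qquad\text{for all }k\in\omega,\ F\subseteq N\text{ and }j\in N\setminus F.
\]

We first show that $\mu^N$-almost every $w\in S_X^N$ is free. There are only countably many triples $(k,F,j)$, so we may fix one. Let $r=N-j-1$, and write $w=v\cat y\cat z$ with $v\in S_X^j$, $y\in S_X$ and $z\in S_X^r$. Fix $v$. Since $j\notin F$, the functional
\[
\varphi(z)=\varphi_k\big((v\cat y\cat z)_F\big)
\]
does not depend on $y$. Apply Proposition~\ref{prop:control} to the measure $\mu^r$ and the map $\varphi$, and let $D$ be the resulting set. As $\mu$ is annihilating and $\kappa$-additive, $\mu(S_X\cap D_\perp)=1$. So, for $\mu$-almost every $y$, we have $\varphi(z)(y)=0$ for $\mu^r$-almost every $z$. In other words, the section at $v$ of the set $\{w\mid\varphi_k(w_F)(w_j)\ne0\}$ is $(\mu\ltimes\mu^r)$-null. Since $v$ was arbitrary, this set is $\mu^N$-null.

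Say that a finite tuple $t$ of unit vectors is \emph{good} if, for every $r\in\omega$, the tuple $t\cat z$ is free for $\mu^r$-almost every $z$. We have the following:
\begin{enumerate}[label={\upshape(\roman*)}]
\item\label{good1} The empty tuple is good.
\item\label{good2} Every good tuple is free.
\item\label{good3} If $t$ is good, then $t\cat y$ is good for $\mu$-almost every $y$.
\end{enumerate}
Item~\ref{good1} is what we have just proved, and \ref{good2} is the case $r=0$ of the definition. For \ref{good3}, the identity $\mu^{r+1}=\mu\ltimes\mu^r$ gives, for each $r$, a set of measure one of vectors $y$ such that $t\cat y\cat z$ is free for $\mu^r$-almost every $z$. It remains to intersect these countably many sets.

We now choose $y_\xi\in S_X$ by recursion on $\xi<\kappa$, so that the tuple $y_G=\langle y_\xi\mid\xi\in G\rangle$, listed in increasing order of indices, is good for every finite $G\subseteq\kappa$. At stage $\xi$ there are fewer than $\kappa$ finite sets $G\subseteq\xi$, and each $y_G$ is good by \ref{good1} and the induction hypothesis. By \ref{good3} and $\kappa$-additivity, there is $y_\xi$ such that all the tuples $y_G\cat y_\xi$ are good.

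Finally, let $F\subseteq G\subseteq\kappa$ be finite, and let $c_\xi$ be scalars. By \ref{good2}, each $\varphi_k(y_F)$ vanishes at $y_\xi$ for all $\xi\in G\setminus F$. So \eqref{eq:norming} gives
\[
\Big\|\sum_{\xi\in F}c_\xi y_\xi\Big\|
=\sup_k\Big|\varphi_k(y_F)\Big(\sum_{\xi\in G}c_\xi y_\xi\Big)\Big|
\le\Big\|\sum_{\xi\in G}c_\xi y_\xi\Big\|.
\]
This is \eqref{eq:unc} with $C=1$.
\end{proof}

\section{Proof of Theorem~\ref{thm:main2}}\label{sec:thm2}

The following statement is used for both remaining theorems.

\begin{proposition}\label{prop:general}
Suppose that $\cc$ is real-valued measurable. Let $S$ be a join-semilattice whose principal ideals have cardinality less than $\cc$ and which carries a fine $\cc$-additive measure. Let $X$ be a Banach space of density greater than $\cc$. If $|X^*|\le|S|$ or $2^{\cc^+}\le|S|$, then $X$ contains an unconditional basic sequence of length $\cc$.
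\end{proposition}

\begin{proof}
If $2^{\cc^+}\le|S|$, replace $X$ by a closed subspace of density exactly $\cc^+$. A functional on this subspace is determined by its values on a dense set, so the dual has cardinality at most $\cc^{\cc^+}=2^{\cc^+}$. In either case, then, we may assume that $|X^*|\le|S|$.

By Theorem~\ref{thm:prikry}, $|X|>\cc=2^\lambda$ for every infinite $\lambda<\cc$. By Proposition~\ref{prop:annihilating}, $X$ has a $\cc$-additive annihilating measure. Now apply Theorem~\ref{thm:main1}. Both of its alternatives give an unconditional basic sequence of length $\cc$, since the unit vector basis of $\ell_1(\cc)$ is one.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main2}]
The case $m=0$ of the hypothesis says that $\cc$ is real-valued measurable, so $\cc$ is regular. By Proposition~\ref{prop:fine}, some $(n+1,\cc)$-semiladder $S$ of cardinality $\cc^{+n}$ carries a fine $\cc$-additive measure. Both assertions follow by applying Proposition~\ref{prop:general} to $S$.
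\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:asplund}]
Pass to a closed subspace $X$ of density $\cc^+$. It is again an Asplund space, so $X^*$ also has density $\cc^+$. Hence $|X^*|\le(\cc^+)^{\aleph_0}=\cc^+$, and Theorem~\ref{thm:main2} applies with $n=1$.
\end{proof}

\section{Proof of Theorem~\ref{thm:main3}}\label{sec:thm3}

In the ground model $\mathbf V$, let $\lambda=2^{\kappa^+}$, and let $S$ be the join-semilattice $([\lambda]^{<\kappa},\cup)$. Then $|S|\ge\lambda$. The principal ideal of $s\in S$ has cardinality $2^{|s|}$, which is less than $\kappa$ because $\kappa$ is strongly inaccessible.

By strong compactness, there is a $\kappa$-complete ultrafilter $\mathcal U$ on $S$ that contains $\{s\in S\mid\xi\in s\}$ for every $\xi<\lambda$. By $\kappa$-completeness, $\mathcal U$ contains every upper cone of $S$. There is also a nonprincipal $\kappa$-complete ultrafilter $\mathcal W$ on $\kappa$.

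Let $G$ be generic for the measure algebra of $2^\kappa$. This algebra is ccc and has cardinality $\kappa$. So $\mathbf V[G]$ has the same cardinals as $\mathbf V$, and counting names shows that it satisfies $\cc=\kappa$ and $2^{\cc^+}=\lambda$.

Work in $\mathbf V[G]$. Theorem~\ref{thm:solovay}, applied to $\mathcal W$, gives a $\cc$-additive measure on $\cc$ that vanishes on singletons. Thus $\cc$ is real-valued measurable. The same theorem, applied to $\mathcal U$, gives a fine $\cc$-additive measure on the ground-model semilattice $S$. The principal ideals of $S$ still have cardinality less than $\cc$, and $|S|\ge2^{\cc^+}$. By Proposition~\ref{prop:general}, every Banach space of density greater than $\cc$ contains an unconditional basic sequence of length $\cc$. \qed

\begin{remark}\label{rmk:local}
The proof uses only that $\kappa$ is $2^{\kappa^+}$-strongly compact. If $\mathbf V$ satisfies $\mathsf{GCH}$, then $|S|=\lambda=\kappa^{++}$. In that case $\mathbf V[G]$ satisfies $2^{\cc^+}=\cc^{++}$, and by Proposition~\ref{prop:fine} it satisfies all the hypotheses of Theorem~\ref{thm:main2} with $n=2$.
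\end{remark}

\section{Open questions}\label{sec:questions}

We have not shown that our large cardinal hypothesis is optimal. The functionals given by Proposition~\ref{prop:control} depend on the measure under construction, and this is why we arrange in advance that \emph{every} functional vanishes almost everywhere. A measure on $\cc$ alone does not seem to allow this.

\begin{question}
If $\cc$ is real-valued measurable, is $\nc=\cc^+$?
\end{question}

In view of Corollary~\ref{cor:asplund}, there is also an intermediate question.

\begin{question}
If $\cc$ and $\cc^+$ carry uniform $\cc$-additive measures, is $\nc=\cc^+$, whatever the value of $2^{\cc^+}$?
\end{question}

We have used only the part of \cite{Not25} that is provable in $\mathsf{ZFC}$. The more coherent ladders that Notaro obtains from square sequences might serve in the opposite direction, to step the space of Argyros and Tolias up by one cardinal.

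\begin{question}
Does $\square_{\cc}$ imply that there is a Banach space of density $\cc^+$ with no unconditional basic sequence?
\end{question}

\end{document}
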